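\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\IC}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Ql}{\overline{\mathbb{Q}}_\ell}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\cA}{\mathscr{A}}
\newcommand{\cF}{\mathscr{F}}
\newcommand{\cL}{\mathscr{L}}
\newcommand{\cV}{\mathscr{V}}
\DeclareMathOperator{\Sw}{Sw}
\DeclareMathOperator{\rig}{rig}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\El}{El}
\DeclareMathOperator{\Kl}{Kl}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
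\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}

\title{Rigid Local Systems of Types $F_4$, $E_6$, $E_7$ and $E_8$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the Katz--Arinkin algorithm reaches every exceptional simple algebraic group. There is an irreducible rigid connection of rank $26$ over $\IC$ with differential Galois group $F_4$. In suitable positive characteristics there are irreducible rigid $\ell$-adic local systems of ranks $26$, $27$, $56$ and $248$ with monodromy groups $F_4$, $E_6$, $E_7$ and $E_8$. In characteristic $3$ the group $E_8$ arises from a single Fourier transform of an explicit sheaf of rank one.
\end{abstract}

\maketitle

\section{Introduction}

An irreducible local system $\cF$ on an open subset $j:U\hookrightarrow\PP^1$ is called \emph{rigid} if $H^1(\PP^1,j_*\End\cF)=0$. It is then determined by its local monodromy. Katz \cite{Ka96} proved that the tame rigid local systems are those built from rank one by twists and middle convolutions. Arinkin \cite{Ar} and Deligne extended this to irregular connections by adding the Fourier transform and changes of coordinate. It is natural to ask which monodromy groups these elementary operations produce, and above all which exceptional ones.

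For $G_2$ the answer is well developed. Katz found this group for hypergeometric equations of order $7$ and for the sums
\begin{equation}\label{katzsum}
\sum_t\chi_2(t)\,\psi(t^7+zt),
\end{equation}
where $\chi_2$ is the quadratic character and $\psi$ is an additive character \cite{Ka90}. Dettweiler and Reiter \cite{DR} classified the tame rigid local systems of rank $7$ with group $G_2$ and used them to construct motives. Jakob classified the irregular connections whose slopes have numerator $1$ \cite{J1} and treated their wildly ramified counterparts \cite{J2}. We know of no other exceptional group in the literature on rigid local systems in this sense.

The other exceptional groups were reached by a different route. The $G$-local systems of Frenkel and Gross \cite{FG} and of Heinloth, Ng\^o and Yun \cite{HNY} satisfy the weaker condition in which $\End\cF$ is replaced by the adjoint representation of $G$. For $E_8$ this is a condition on $248$ of the $61504$ dimensions of $\End\cF$, and it does not lead to a reduction to rank one. In this article ``rigid'' always has the strong meaning. We show that all exceptional groups occur nevertheless.

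Our first result is in characteristic zero. As in \cite{J1}, let $\El(m,\alpha,1)$ be the push-forward of the formal connection $d+d(\alpha/u)$ along $u\mapsto u^m$. We write $\zeta_n=e^{2\pi i/n}$.

\begin{thm}\label{thmA}
There is an irreducible rigid connection of rank $26$ on $\mathbb{G}_{m,\IC}$ with differential Galois group $F_4$. It is regular singular at $0$, with semisimple monodromy having each $13$th root of unity as a double eigenvalue. Its formal type at $\infty$ is
\[
\El(12,1,1)\oplus\El(12,1+\zeta_{12},1)\oplus(\zeta_3,\zeta_3^{-1}).
\]
\end{thm}

The second result concerns $\ell$-adic sheaves. The groups are simply connected.

\begin{thm}\label{thmB}
For each row of the following table there is an irreducible rigid $\Ql$-local system on $\Gm$ over $\overline{\FF}_p$ with geometric monodromy group $G$. At $0$ it is tame and semisimple, and the table lists the multiplicities of the eigenvalues, with exponents denoting repetition. At $\infty$ the table lists the rank and the Swan conductor of each irreducible summand.
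\begin{center}
\begin{tabular}{c c c c c}
$G$ & $p$ & rank & $0$ & $\infty$\\
\hline\\[-8pt]
$F_4$ & $\ge 19$ & $26$ & $(2^{13})$ & $(12,1)^2,\ (1,0)^2$\\[3pt]
$E_6$ & $13$ & $27$ & $(2^{12},1^3)$ & $(12,1)^2,\ (1,0)^3$\\[3pt]
$E_7$ & $3$ & $56$ & $(3^{18},2)$ & $(54,3),\ (1,0)^2$\\[3pt]
$E_8$ & $3$ & $248$ & $(8^{31})$ & $(216,7),\ (32,1)$
\end{tabular}
\end{center}
Each of these local systems is obtained from one of rank one by Fourier transforms, rank one twists and M\"obius transformations.
\end{thm}

After a Kummer pull-back, the system of type $E_8$ needs only one step of the algorithm. This gives an analogue of \eqref{katzsum}. Fix a non-trivial character $\psi$ of $\FF_3$, extend it to $\FF_{3^n}$ by the trace, and let $\Gamma_n=\sum_{t\in\FF_{3^n}^\times}\chi_2(t)\psi(t)$.

\begin{thm}\label{thmC}
The lisse sheaf of rank $248$ on $\A^1_{\FF_3}$ with trace function
\[
z\longmapsto\frac{1}{\Gamma_n}\sum_{t\in\FF_{3^n}^\times}\chi_2(t)\,\psi\bigl(t^{217}-t^{31}-t^{-31}+zt\bigr),\qquad z\in\FF_{3^n},
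\]
has geometric and arithmetic monodromy group $E_8$, acting in the adjoint representation.
\end{thm}

By Deligne's equidistribution theorem these sums are distributed, as $n\to\infty$, like the adjoint trace of a random element of the compact group $E_8$. The sheaf lies in the first cohomology of a family of curves. That abelian varieties in positive characteristic can have exceptional monodromy was shown by B\"ultel \cite{Bu} with a deformation argument.

Our examples are Kloosterman sheaves in the sense of \cite{HNY} and their de Rham analogue. Two choices make them rigid. First, we choose a regular element at $0$ whose eigenvalues in the smallest representation coincide as often as irreducibility allows, or nearly so. Except for $E_6$ it has order $h+1$, where $h$ is the Coxeter number. Second, for $E_6$, $E_7$ and $E_8$ we choose a characteristic in which the Swan conductor of $\End\cF$ at $\infty$ drops. For $E_7$ and $E_8$ this characteristic divides the order of the Weyl group, so the general description of the inertia group by Gross and Reeder \cite{GR} does not apply. Determining this group is the main step.

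Monodromy of order $h+1$ is familiar from Airy connections, which are Kummer pull-backs of degree $h+1$. Their differential Galois groups were computed by Kamgarpour and Sage \cite{KS}, and $\ell$-adic versions were constructed by Jakob, Kamgarpour and Yi \cite{JKY}. The observation that the adjoint Airy connection has a Fourier transform of small rank is due to Bertola, Dubrovin and Yang \cite{BDY}; see also \cite{DYZ}.

Section \ref{local} collects facts on rigidity and ramification, and Section \ref{kloost} defines the local systems. In Section \ref{structure} we determine their local structure and prove that they are irreducible and rigid. Section \ref{proofAB} completes the proof of Theorems \ref{thmA} and \ref{thmB}, and Section \ref{proofC} proves Theorem \ref{thmC}. In positive characteristic we use the classification of finite subgroups of exceptional groups to exclude finite monodromy.

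\section{Rigid Local Systems and Local Data}\label{local}

We identify $\Ql$ with $\IC$. A \emph{local system} on $\Gm$ is either a lisse $\Ql$-sheaf over $\overline{\FF}_p$ or an algebraic connection over $\IC$. For a connection, ``tame'' means regular singular, $\Sw$ is the irregularity, $I_x$ is the local differential Galois group and $j_*$ is the middle extension.

If $\cF$ is tame at $0$, the Euler--Poincar\'e formula reads
\[
\chi(\PP^1,j_*\cF)=\dim\cF^{I_0}+\dim\cF^{I_\infty}-\Sw_\infty(\cF).
\]
In particular the index of rigidity is
\begin{equation}\label{rigformula}
\rig(\cF)=\dim(\End\cF)^{I_0}+\dim(\End\cF)^{I_\infty}-\Sw_\infty(\End\cF).
\end{equation}
If $\cF$ is irreducible, then $\rig(\cF)=2-\dim H^1(\PP^1,j_*\End\cF)\le2$, with equality exactly when $\cF$ is rigid. The index is preserved by the Fourier transform; see \cite[Chapter 3]{Ka96} and \cite{BE}.

\begin{lem}\label{basic}
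Let $\cF$ be an irreducible local system on $\Gm$ which is tame at $0$ and has slopes $<1$ at $\infty$.
\begin{enumerate}
\item If $\cF$ is tame at $\infty$, it has rank one, and its characters at $0$ and $\infty$ have the same order. This always applies to $\det\cF$.
\item If $\cF$ is not tame at $\infty$, every eigenspace of the monodromy at $0$ has dimension at most $\Sw_\infty(\cF)$.
\end{enumerate}
\end{lem}

\begin{proof}
The irreducible tame local systems on $\Gm$ are the Kummer sheaves. The slope of $\det\cF$ is an integer less than $1$. This proves (1). For (2), note that $\chi(\PP^1,j_*(\cF\otimes\cL))\le0$ for every Kummer sheaf $\cL$, since there is no cohomology in degrees $0$ and $2$.
\end{proof}

Let $D$ be a finite quotient of an inertia group in characteristic $p$. Then $D=P\rtimes\langle\gamma\rangle$, where $P$ is the wild inertia group and $\gamma$ has order prime to $p$. Let $D^u$ be the upper numbering filtration, which is compatible with quotients. The following facts come from \cite[Chapter IV, \S\S2--3]{Se}.
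\begin{itemize}
\item[(R1)] For $u>0$ the group $D^u/D^{u+}$ is an isotypic $\FF_p[\gamma]$-module. The last non-trivial $D^u$ is central in $P$.
\item[(R2)] If $u$ is the smallest positive break, then the order of $\gamma$ acting on $D^u/D^{u+}$ is the denominator of $u$.
\end{itemize}
A simple $\FF_p[\gamma]$-module is a finite field on which $\gamma$ acts by a scalar. Hence all $\gamma$-orbits of non-zero elements have the same length, which we call the \emph{period} of the module. The dimension of the module is the order of $p$ modulo the period.

\section{Kloosterman Sheaves and Connections}\label{kloost}

From now on $(G,p)$ is one of the pairs in Theorem \ref{thmB}, or $(F_4,0)$. Let $V$ be an irreducible representation of $G$ of dimension $26$, $27$, $56$ or $248$ respectively. We write $\fg$ for the Lie algebra, $T$ for a maximal torus, $W$ for the Weyl group, $r$ for the rank and $\rho^\vee$ for half the sum of the positive coroots.

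\subsection{The Monodromy at Zero}\label{zero}
We define a regular element $s\in T$.

For $F_4$, $E_7$ and $E_8$, where $h+1=13$, $19$ and $31$, let $s=(2\rho^\vee)(\zeta_{h+1})$. Kac coordinates show that the regular elements of order $h+1$ form a single conjugacy class, and the same holds in $E_6$. The eigenvalues of $s$ are read off from the principal $\SL_2$. On $\fg$, pairing the exponents $m$ and $h-m$ shows that each $(h+1)$-st root of unity occurs $r$ times. For $F_4$ we have $26=17+9$, and each $13$th root of unity occurs twice in $V$. For $E_7$ we have $56=28+18+10$. Here $1$ occurs twice and each other $19$th root of unity occurs three times.

For $E_6$ let $V$ have highest weight $\omega_1$, put $\xi=\rho^\vee+\omega_1^\vee$, and let $s=\exp(2\pi i\xi/15)$. The positive roots take values between $1$ and $12$ on $\xi$, so $s$ is regular. Under $D_5$ we have $27=1+16+10$, and the eigenvalues of $\xi-\frac13$ on the three summands are
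\[
9;\qquad -3,\dots,7\ \text{ and }\ 0,\dots,4;\qquad -9,\dots,-1\ \text{ and }\ -5.
\]
So the eigenvalues of $s$ on $V$ are
\begin{equation}\label{E6spec}
\zeta_{45}^{3j+1}\quad(0\le j<15),\qquad\text{simple for }j=5,8,11\text{ and double otherwise.}
\end{equation}

In the four cases the centraliser of $s$ in $\End V$ has dimension $52$, $51$, $166$ and $1984$.

\subsection{Positive Characteristic}

\begin{prop}\label{existence}
Let $p>0$. There is a $G$-local system on $\Gm$ over a finite field of characteristic $p$ which is tame at $0$ with monodromy $s$, and for which the image $D\subset G$ of $I_\infty$ is finite and satisfies
\begin{equation}\label{simplewild}
\Sw(\fg)=r,\qquad \fg^D=0.
\end{equation}
\end{prop}

\begin{proof}
Choose a finite field $k$ such that the order of $s$ divides $|k^\times|$. Then $s$ defines a character $\chi$ of the $k$-points of the maximal torus of the split group dual to $G$. Fix an affine generic character $\phi$ defined over $\FF_p$.

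Consider the automorphic functions over $k(x)$ which are unramified on $\Gm$, transform by $\chi$ under the Iwahori subgroup at $0$, and transform by $\phi$ under the pro-unipotent Iwahori subgroup at $\infty$. By \cite[Section 2]{HNY} they are cuspidal, there is one of them up to scalars on each component of the moduli stack, and they yield a Hecke eigenform whose eigenvalue is a $G$-local system $\Kl(\phi,\chi)$. The corresponding automorphic representation is a constituent of a principal series with inertial character $\chi$ at $0$, and a simple supercuspidal representation containing $\phi$ at $\infty$.

By \cite{La,GL}, in each representation of $G$ the semisimplified local monodromy depends only on the local component, compatibly with parabolic induction and with unramified twists. At $0$ it is therefore tame with semisimple part $s$. There is no unipotent part because $s$ is regular. At $\infty$ the semisimplified inertia representation on $\fg$ is the same as for $\chi=1$. In that case \cite[Theorem 2]{HNY} says that it has Swan conductor $r$ and no invariants. The absence of invariants forces the logarithm of the unipotent monodromy to vanish, so $D$ is finite.
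\end{proof}

We denote by $\cV$ the local system attached to the representation $V$.

For $G=F_4$ and $E_6$ our $p$ does not divide $|W|$. In this situation \eqref{simplewild} determines $D$, by \cite[Proposition 9.4]{GR}; see also \cite[Corollary 2.15]{HNY}. Up to conjugacy, $P\subset T$, $\fg^P=\operatorname{Lie}T$, and $\gamma$ lifts a Coxeter element. Moreover $P$ is a simple $\FF_p[\gamma]$-module of period $h=12$, and its break is $1/12$.

\subsection{Characteristic Zero}
Let $G=F_4$. Let $N$ be a sum of non-zero root vectors for the negative simple roots and let $E$ be a highest root vector. We consider the following variant of the connection of \cite{FG}:
\[
\nabla=d+\Bigl(N+\frac{\rho^\vee}{13}+zE\Bigr)\frac{dz}{z}.
\]
Again $\cV$ denotes the connection attached to $V$. The residue at $0$ is conjugate to $\rho^\vee/13$, whose eigenvalues on $\fg$ lie in $(-1,1)$. So the monodromy at $0$ is regular of order $13$, hence conjugate to $s$.

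Put $z=u^{12}$. A gauge transformation by a power of $\rho^\vee(u)$ brings $\nabla$ to the form $d+\bigl(12u(N+E)+\kappa\rho^\vee\bigr)\,du/u$ with a constant $\kappa$. By \cite{Ko}, the element $N+E$ is regular semisimple, and $\rho^\vee(\zeta_{12})$ acts on its centraliser as a Coxeter element. After conjugation we may call this centraliser $T$. Thus the image of $I_\infty$ is generated by a non-trivial subtorus $P\subset T$, the exponential torus, and by a lift $\gamma$ of a Coxeter element. All non-zero slopes are $1/12$. The characteristic polynomial $\Phi_{12}$ of the Coxeter element is irreducible over $\Q$, so $P=T$.

\section{On Local Systems of Exceptional Type}\label{structure}

\subsection{Local Structure}

\begin{prop}\label{locF4E6}
Let $G=F_4$ or $E_6$. At $\infty$ we have $V=U_1\oplus U_2\oplus V^P$, where $U_i$ is irreducible of rank $12$ with Swan conductor $1$ and $\det(\gamma|U_i)=-1$. The eigenvalues of $\gamma$ on $V^P$ are $\zeta_3^{\pm1}$ for $F_4$, and $1,\zeta_3^{\pm1}$ for $E_6$. For $E_6$ we have $U_1\cong U_2$.
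\end{prop}

\begin{proof}
All lifts of a Coxeter element are conjugate, so $\gamma$ is conjugate to $\rho^\vee(\zeta_{12})$ and $\gamma^{12}=1$. For $F_4$ the $24$ non-zero weights of $V$ are roots, so they are non-trivial on $P$. For $E_6$ the group $P$ is generated by a regular element of order $13$. Since $27=17+9+1$, the trivial character of $P$ occurs three times in $V$ and every other character occurs twice.

In both cases $\gamma$ permutes the non-trivial characters in orbits of length $12$. This gives $U_1$ and $U_2$, on each of which $\gamma$ acts as a $12$-cycle, and it gives $U_1\cong U_2$ for $E_6$. Removing two copies of each $12$th root of unity from the spectrum of $\rho^\vee(\zeta_{12})$ leaves the stated eigenvalues on $V^P$.
\end{proof}

For the rest of this subsection $p=3$ and $G=E_7$ or $E_8$. We use only \eqref{simplewild}. The elements of order $3$ in the adjoint groups are listed by their Kac coordinates. Their centralisers have the following types, and the numbers in brackets are traces on the Lie algebra.
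\begin{center}
\begin{tabular}{c c c}
 & first kind & second kind\\
\hline\\[-8pt]
$E_6$ & $D_5T_1,\ A_5T_1,\ A_4A_1T_1$ & $A_2^3\ (-3),\ \ D_4T_2\ (6)$\\[3pt]
$E_7$ & $E_6T_1,\ D_6T_1,\ A_6T_1,\ D_5A_1T_1$ & $A_5A_2\ (-2)$\\[3pt]
$E_8$ & $E_7T_1,\ D_7T_1$ & $A_8\ (-4),\ \ E_6A_2\ (5)$
\end{tabular}
\end{center}
The centralisers are connected, except for the two classes of the second kind in $E_6$. An element of the first kind lies in the central torus of its centraliser.

\begin{lem}\label{bounds}
\begin{enumerate}
\item The Lie algebra $\fg^P$ is abelian.
\item All breaks of $D$ are at most $7/54$ for $E_7$ and at most $8/114$ for $E_8$. The group $P$ acts trivially on every representation of $D$ of dimension at most $7$, respectively $14$.
\item The group $P$ has a quotient $X$ which is a simple $\FF_3[\gamma]$-module of period at least $19$, respectively $31$.
\end{enumerate}
\end{lem}

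\begin{proof}
The algebra $\fg^P$ is reductive and $\gamma$ has no fixed vector on it. An automorphism of finite order of a non-zero semisimple Lie algebra has a fixed vector. This proves (1), and it shows that $\dim\fg^P\le r$.

The last ramification group contains an element of order $3$. By the table, its fixed space in $\fg$ has codimension at least $54$, respectively $114$. This bounds the largest break. A representation of the stated dimension then has Swan conductor less than $1$, so it is tame.

The smallest positive break $u$ satisfies $(\dim\fg-r)u\le r$, that is, $u\le1/h$. By (R2) the order of $\gamma$ on $P/D^{u+}$ is at least $h$. It is prime to $3$ and $3$ divides $h$, so (3) follows from (R1).
\end{proof}

Choose $M\subset G$ minimal among the connected reductive subgroups of maximal rank which are normalised by $D$. We may assume $T\subset M$. The group $N_G(M)/M$ is isomorphic to the stabiliser in $W$ of a base of the root system of $M$. It has a faithful representation of dimension $r$, so Lemma \ref{bounds}(2) gives
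\[
P\subset M.
\]
Let $M_1$ be a simple factor of the adjoint group of $M$, with Lie algebra $\fm_1$. Let $l$ be the length of its $\gamma$-orbit, which is prime to $3$. The image $Q_1$ of $P$ in $M_1$ is non-trivial by Lemma \ref{bounds}(1).

\begin{lem}\label{nontoral}
Let $Z$ be a minimal non-trivial $\gamma^l$-stable subgroup of the centre of $Q_1$.
\begin{enumerate}
\item The group $Z$ is not contained in a torus of $M_1$. In particular $M_1$ has type $A_2$, $A_5$, $A_8$, $E_6$, $E_7$ or $E_8$.
\item Suppose that $M_1$ is exceptional. Then every non-trivial element of $Z$ is of the second kind. If $\fh=\fm_1^Z$ is non-zero, then $P$ acts non-trivially on $\fh$.
\end{enumerate}
\end{lem}

\begin{proof}
The group $Z$ is a simple $\FF_3[\gamma^l]$-module. If it lay in a torus, the connected centraliser in $M$ of $Z$ and its $\gamma$-conjugates would contradict the minimality of $M$. So $3$ is a torsion prime of $M_1$ \cite{St}, which leaves the listed types.

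In (2) we have $l=1$. For $y$ of the first kind let $T_y\ni y$ be the central torus of its centraliser. If $y'$ is of the first kind and commutes with $y$, then $y'$ centralises $T_y$, and hence $T_y$ centralises $T_{y'}$. So commuting elements of the first kind lie in a common torus. As $Z$ is generated by the $\gamma$-orbit of any non-trivial element, it contains no such element.

Finally, $\fh$ is reductive and stable under $D$. If $P$ acts trivially on it, it is abelian. If it were also non-zero, its centraliser in $M$ would contradict minimality.
\end{proof}

\begin{lem}\label{typeM}
For $G=E_7$ the group $M$ has type $E_6T_1$. For $G=E_8$ it has type $A_2^4$, the four factors are permuted cyclically by $\gamma$, and the image of $P$ in $\PGL_3^4$ is a simple module $(\FF_3^2)^4$ of period $32$.
\end{lem}

\begin{proof}
We first show $M\neq G$. Suppose otherwise and take $Z$ and $\fh$ as in Lemma \ref{nontoral}, with $|Z|=3^k$. Since centralisers of elements of order $3$ are connected, $k\ge3$. The dimension of $\fh$ is the average of the trace over $Z$.

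For $E_7$ this average is $135/3^k-2$. So $k=3$ and $\dim\fh=3$, and Lemmas \ref{bounds}(2) and \ref{nontoral}(2) contradict each other.

For $E_8$ the average is at most $5+243/3^k\le14$, so the same two lemmas give $\fh=0$. If $Z$ has $a$ elements of trace $-4$ and $b$ elements of trace $5$, then $4a-5b=248$. The period of $Z$ divides $a$ and $b$, hence it divides $8\cdot31$. This forces $k\le2$ or $k\ge30$. But a finite $3$-subgroup of $G$ normalises a maximal torus \cite{BS}, so $k\le8+5$. This is a contradiction.

Now we locate the composition factor $X$ of Lemma \ref{bounds}(3). On the centre of $M$ the element $\gamma$ acts as an element of $W$ of order prime to $3$. Its eigenvalues have orders $d$ with $\varphi(d)\le r$, so $d\le14$ for $E_7$ and $d\le20$ for $E_8$. Hence $X$ does not occur in the centre of $M$. It therefore occurs in the image of $P$ in the product of the $\gamma$-conjugates of some factor $M_1$.

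Suppose $M_1=\PGL_n$. Commutators of lifts define an alternating form on $Z$, preserved by $\gamma^l$ up to sign. It is non-zero because $Z$ lies in no torus, and so it is non-degenerate because $Z$ is simple. The centraliser of $Z$, which contains $Q_1$, is then $Z\times\PGL_m$ with $n=m|Z|^{1/2}$.
\begin{itemize}
\item For $n=6$ we have $l=1$. All composition factors of $Q_1$ have dimension at most $2$, hence period at most $8$.
\item For $n=9$ we have $G=E_8$ and $l=1$. If $m=3$, all composition factors have dimension at most $3$, hence period at most $26$. If $m=1$, then $Q_1=Z\cong\FF_{81}$, and $\gamma$ acts by a scalar $\lambda$ with $\lambda^{10}=\pm1$. The period is at most $20$.
\item For $n=3$ we have $Q_1=Z\cong\FF_3^2$, and the period of $X$ divides $8l$.
\end{itemize}
Only $n=3$ and $l=4$ is compatible with the period of $X$. In that case $G=E_8$, the period is $32$, and $\dim X=8$. So $X$ is all of $(\FF_3^2)^4$.

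The remaining possibility is that $M_1$ has type $E_6$. In $E_8$ the centraliser of $\fe_6$ would be a $D$-stable copy of $\mathfrak{sl}_3$, which contradicts parts (1) and (2) of Lemma \ref{bounds}. In $E_7$ we get $M$ of type $E_6T_1$.
\end{proof}

\begin{prop}\label{locE8}
For $G=E_8$ the representation $V=\fg$ of $D$ is the sum of two irreducible representations. One is $\fm=\operatorname{Lie}M$, of rank $32$ and Swan conductor $1$. The other has rank $216$ and Swan conductor $7$. Moreover $\Sw(\End V)=1984$.
\end{prop}

\begin{proof}
Let $Q=(\FF_3^2)^4$ be the image of $P$ in $\PGL_3^4$. The space $\fm$ is the sum of $32$ distinct non-trivial characters of $Q$. They form one $\gamma$-orbit, so $\fm$ is irreducible. By (R2) the break of $Q$ has denominator $32$. It is at most $8/114$, so it equals $1/32$. Hence $\Sw(\fm)=1$ and $\Sw(\fg/\fm)=7$.

The centre $C$ of $M$ is isomorphic to $\FF_3^2$. Each of its eight non-trivial characters has a $27$-dimensional eigenspace in $\fg/\fm$, which is a tensor product of three-dimensional representations of three of the factors $\SL_3$. Since $P$ maps onto $Q$, commutators in $P$ generate $C$, and $P$ acts irreducibly on each eigenspace. The element $\gamma$ permutes the four lines of $C$ cyclically, so it acts on $C$ with order $8$. It is therefore transitive on the eight eigenspaces, and $\fg/\fm$ is irreducible.

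The slope $7/216$ of $\fg/\fm$ exceeds $1/32$. So the last ramification group acts trivially on $\fm$, and it equals $C$. Thus a character of $Q$ has slope $1/32$ if it is non-trivial, and a representation of $P$ without $C$-invariants has slope $7/216$. In $\End V$ the $C$-invariants have dimension $32^2+8\cdot27^2=6856$, and the $P$-invariants have dimension $32+8=40$. We obtain
\[
\Sw(\End V)=\frac{7\,(248^2-6856)}{216}+\frac{6856-40}{32}=1771+213=1984.\qedhere
\]
\end{proof}

\begin{prop}\label{locE7}
For $G=E_7$ the representation $V$ of $D$ is the sum of an irreducible representation of rank $54$ and Swan conductor $3$, and of two tame characters on which $\gamma$ acts by $\pm i$. Moreover $\Sw(\End V)=167$. The representation $\fg$ is the sum of a tame character of order $2$, an irreducible representation of rank $54$ and Swan conductor $3$, and a representation of rank $78$ with the single slope $2/39$.
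\end{prop}

\begin{proof}
Let $M'\subset M$ be the derived group, which is simply connected of type $E_6$, and let $R$ be its representation of dimension $27$. As $M'$-modules,
\[
V=R\oplus R^*\oplus\IC^2,\qquad \fg=\fe_6\oplus R\oplus R^*\oplus\IC.
\]
Since $\fg^D=0$, the element $\gamma$ acts by $-1$ on the last summand. So it interchanges $R$ and $R^*$, and it interchanges the two weight lines in $\IC^2$. As it preserves the symplectic form, its eigenvalues on $\IC^2$ are $\pm i$. By Lemma \ref{bounds}(2) the group $P$ acts trivially on $\IC^2$, so $P\subset M'$.

Let $Q$ be the image of $P$ in $M'/\mu_3$ and let $Q^u$ be its last ramification group. Choose the subgroup $Z$ of Lemma \ref{nontoral} inside $Q^u$. It is not cyclic, so $\fh=\fe_6^Z$ has dimension at most $6+72/9=14$. A non-trivial element of $Z$ has disconnected centraliser. Any lift of it to $M'$ is therefore conjugate to its multiples by $\mu_3$, and has three eigenvalues of multiplicity $9$ and trace zero on $R$.

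Suppose $\fh\ne0$. Then $\fh$ is wild, so $u\ge1/14$. The fixed space of $D^u$ in $\fg$ has dimension at most $14+9+9+1=33$. This gives $\Sw(\fg)\ge100/14>7$, which is false. Hence $\fh=0$, and $\fe_6$ has the single slope $u$.

If $Z$ has $a$ elements of trace $-3$ and $b$ elements of trace $6$, then $\fh=0$ means $a-2b=26$. So the period of $Z$ is $13$ or $26$, and $Z\cong\FF_3^3$. The commutator form on $Z$ with values in $\mu_3$ has a non-zero radical, so it vanishes. Thus the preimage $\widetilde Z$ of $Z$ in $M'$ is abelian. By the vanishing of traces, $R$ is the sum of the $27$ distinct characters of $\widetilde Z$ which extend the central character. The group $P$ permutes these by translations, through a $\gamma$-equivariant homomorphism
\[
P\longrightarrow Y=\Hom(Z,\mu_3).
\]
The module $Y$ is simple of period $13$ or $26$. It is not isomorphic to $Z$, because it is dual to $Z$ as a $\gamma^2$-module and $-1$ is not a power of $3$ modulo $13$.

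Suppose that $P\to Y$ is zero. Then $P$ is diagonal on $R$, hence abelian. By coprime action, $Z$ lifts to a $\gamma$-stable subgroup $Z'\cong Z$ of $P$. It fixes a line in $R$ and a line in $R^*$. So $\fg^{Z'}$ is a $D$-stable Lie algebra of dimension $3$, which is not abelian because the centre of $M$ acts non-trivially on these lines. This contradicts Lemma \ref{bounds}.

Hence $P$ maps onto $Y$. It follows that $\mu_3\subset P$ and that $R$ is irreducible under $P$. So $R\oplus R^*$ is irreducible under $D$, both in $V$ and in $\fg$, with the same Swan conductor $n$. Since $P$ acts faithfully on $R$, the largest break of $D$ is $n/54$. By \eqref{simplewild} we have $u=(7-n)/78$. By (R2) the break of $Y$ is $j/26$ for an integer $j\ge1$. It is smaller than $u$, for otherwise $Y$ would be a quotient of $Q^u\supset Z$, contrary to (R1). Thus
\[
\frac{j}{26}<\frac{7-n}{78}\le\frac{n}{54}.
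\]
The only solution is $n=3$ and $j=1$. So $u=2/39$, and the last ramification group of $D$ is $\mu_3$, with break $1/18$.

In $\End V$ the group $\mu_3$ acts non-trivially on a space of dimension $2\cdot27^2+4\cdot54=1674$. In each of $\End R$ and $\End R^*$ the group $Z$ acts non-trivially on $702$ dimensions, and the remaining $27$ form the regular representation of $Y$. Therefore
\[
\Sw(\End V)=\frac{1674}{18}+2\Bigl(702\cdot\frac{2}{39}+26\cdot\frac1{26}\Bigr)=93+74=167.\qedhere
\]
\end{proof}

\subsection{Global Structure}

\begin{prop}\label{rigid}
In all cases $\cV$ is irreducible and rigid. For $G=E_7$ the adjoint local system is irreducible as well.
\end{prop}

\begin{proof}
For $F_4$, $E_6$ and $E_7$, no tame character of $\cV$ at $\infty$ has the same order as an eigenvalue of $s$. So $\cV$ has no tame constituent, by Lemma \ref{basic}(1). For $E_7$ this already proves irreducibility. For $F_4$ and $E_6$ a proper constituent would contain exactly one of $U_1$ and $U_2$. Its determinant would have even order at $\infty$ and odd order at $0$, which is impossible.

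For $E_8$ a reducible $\cV$ would have a constituent of rank $32$ and Swan conductor $1$. Since $s$ has only $31$ eigenvalues, this contradicts Lemma \ref{basic}(2).

The terms of \eqref{rigformula} are now as follows.
\begin{center}
\begin{tabular}{c c c c c}
$G$ & $\dim(\End V)^{I_0}$ & $\dim(\End V)^{I_\infty}$ & $\Sw(\End V)$ & $\rig$\\
\hline\\[-8pt]
$F_4$ & $52$ & $4$ & $(676-28)/12=54$ & $2$\\[3pt]
$E_6$ & $51$ & $7$ & $(729-57)/12=56$ & $2$\\[3pt]
$E_7$ & $166$ & $3$ & $167$ & $2$\\[3pt]
$E_8$ & $1984$ & $2$ & $1984$ & $2$
\end{tabular}
\end{center}
In the first row we used $U_1\not\cong U_2$. This holds because otherwise the index would be $52+6-52>2$.

Finally consider the adjoint local system of $E_7$. Its tame character at $\infty$ has order $2$, so it has no tame constituent. By Lemma \ref{basic}(2), the rank of each constituent is at most $19$ times its Swan conductor. Since $133=19\cdot7$, equality holds for each of them. The constituent containing the summand of rank $54$ has rank $54+x+y$ and Swan conductor $3+2y/39$, where $x\le1$ and $y\le78$. The equality reads $x+y/39=3$. So $x=1$ and $y=78$.
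\end{proof}

\section{Proof of Theorems \ref{thmA} and \ref{thmB}}\label{proofAB}

The local data in Theorem \ref{thmB} were computed in Sections \ref{zero} and \ref{structure}.

\medskip\noindent
\textbf{The formal type in Theorem \ref{thmA}.}
The exponential factors of $U_1$ and $U_2$ are given by the two orbits of short roots under the Coxeter element $w$, evaluated on an eigenvector of $w$. A short root $\mu$ is not orthogonal to $w\mu$. Otherwise, since $w^4-w^2+1=0$, its orbit would be a subsystem $A_2\times A_2$ of the system $D_4$ of short roots. So one of $\mu\pm w\mu$ is a short root, and the two orbits differ by a factor $1\pm\zeta_{12}$. The product of these two factors is a $12$th root of unity, so we may take the sign $+$ after renumbering. Since $\gamma^{12}=1$, rescaling $z$ gives the stated formal type.

\medskip\noindent
\textbf{The monodromy groups.}
Let $H\subset G$ be the geometric monodromy group, or the differential Galois group. It acts irreducibly on $V$. We first show that $H$ lies in no proper closed subgroup of positive dimension.

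For $E_7$ and $E_8$ this holds because $H$ is irreducible on $\fg$. For $F_4$ and $E_6$ we use the list of maximal closed subgroups of positive dimension \cite{LS}. In $F_4$ none of them is irreducible on $V$. In $E_6$ the irreducible ones are the normalisers of $T$, of $A_2^3$, and of simple subgroups of types $C_4$, $G_2$ and $A_2$ on which $V$ is irreducible and self-dual.

In the first two cases $H$ permutes $27$ lines or three subspaces transitively, through a group of order prime to $13$. The corresponding covering of $\Gm$ is tame, hence a Kummer covering. So $\cV$ is induced from the Kummer covering of degree $3$, and the spectrum of $s$ is stable under multiplication by $\zeta_3$. This contradicts \eqref{E6spec}. In the other three cases the normaliser contains the product of $\mu_3$ and the simple subgroup with index at most $2$. As $s$ has odd order, $s^3$ lies in the simple subgroup and its spectrum is stable under inversion. This again contradicts \eqref{E6spec}.

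In characteristic zero $H$ contains $T$. So $H=F_4$, and Theorem \ref{thmA} is proved.

Let $p>0$ and suppose $H\ne G$. Then the image $\overline H$ of $H$ in the adjoint group is a finite Lie primitive subgroup. By \cite{Al,Bo,CG}, such a group is almost simple, or has socle $\mathrm{Alt}_5\times\mathrm{Alt}_6$ in $E_8$, or lies in one of
\[
3^3.\SL_3(3)\subset F_4,\quad 3^{3+3}.\SL_3(3)\subset E_6,\quad 2^{5+10}.\SL_5(2)\subset E_8,\quad 5^3.\SL_3(5)\subset E_8.
\]
The possible simple socles are listed in \cite{CW,GRy}. We compare with these lists.
\begin{itemize}
\item For $F_4$ the prime $p\ge19$ divides $|\overline H|$. No prime above $17$ occurs in the lists.
\item For $E_6$ the group $\overline H$ has elements of orders $13$ and $15$. The only candidates with order divisible by $65$ have socle $L_2(25)$ or ${}^2F_4(2)'$. They have no element of order $15$.
\item For $E_7$ the order of $\overline H$ is divisible by $19$, and by $13$ because of the period of $Z$. The only candidates with order divisible by $19$ have socle $L_2(19)$, $L_2(37)$ or $U_3(8)$. Their orders are prime to $13$.
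\item For $E_8$ the order of $\overline H$ is divisible by $3^{10}\cdot31$. The only candidates with order divisible by $31$ lie in the last two groups displayed above, or have socle $L_2(31)$, $L_2(32)$, $L_2(61)$ or $L_3(5)$. Their orders are not divisible by $27$.
\end{itemize}
Hence $H=G$ in every case.

\medskip\noindent
\textbf{Reduction to rank one.}
In characteristic zero this is Arinkin's theorem. Our positive characteristics may be smaller than the rank, so we carry out the reduction directly.

Let $\cF$ be irreducible on $\Gm$, tame and semisimple at $0$, with slopes $<1$ and Swan conductor $n>0$ at $\infty$. Suppose some eigenvalue at $0$ has multiplicity $n$. Twist so that this eigenvalue becomes $1$, take the Fourier transform of the middle extension, and invert the coordinate. By stationary phase (\cite{Lau}, \cite[7.4]{Ka90}) the result is irreducible and lisse on $\Gm$, of rank $\operatorname{rk}\cF-n$. At $0$ it has the remaining eigenvalues of $\cF$. At $\infty$ each wild irreducible summand of type $(d,b)$ is replaced by one of type $(d-b,b)$. The same step applies when a summand has slope $1$. That summand then produces a singular point in $\Gm$, contributing $b$ to the sum of drop and Swan conductor there.

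For $F_4$ and $E_6$ we have $n=2$. After eleven steps both wild summands have type $(1,1)$, and a twelfth step gives a tame rigid local system of rank $2$, respectively $3$. Katz's theorem \cite[Chapter 5]{Ka96} reduces it to rank one. Recall that a middle convolution is composed of two Fourier transforms and a twist.

For $E_7$ we have $n=3$. After seventeen steps the wild summand has type $(3,3)$, and an eighteenth step gives a rigid local system of rank $2$. It is scalar at $0$ and tame with distinct eigenvalues at $\infty$. At one further point its drop and Swan conductor add up to $3$. Drop $1$ and Swan conductor $2$ would give index of rigidity $0$, so the Swan conductor is $1$. After a twist and a M\"obius transformation this is a Kloosterman sheaf of rank $2$, which is a Fourier transform of a sheaf of rank one \cite[Chapter 8]{Ka90}.

For $E_8$ we have $n=8$. After thirty steps the rank is $8$, the monodromy at $0$ is scalar, and the summands at $\infty$ have types $(6,7)$ and $(2,1)$. We twist away the singularity at $0$. The Fourier transform then has rank $7-6=1$. This completes the proof of Theorem \ref{thmB}.\qed

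\section{Proof of Theorem \ref{thmC}}\label{proofC}

Let $G=E_8$ and $p=3$. The pull-back of $\cV$ along $z\mapsto z^{31}$ extends to a lisse sheaf $\cA$ on $\A^1$, still with geometric monodromy group $E_8$. By Proposition \ref{locE8}, its slopes at $\infty$ are $217/216$ with multiplicity $216$ and $31/32$ with multiplicity $32$. By stationary phase, $\cA$ is the Fourier transform of a lisse sheaf $\cL$ of rank $217-216=1$ on $\Gm$, with Swan conductors $31$ at $0$ and $217$ at $\infty$. It remains to identify $\cL$.

\medskip\noindent
\textbf{The shape of $\cL$.}
For $E_8$ the space of automorphic functions in Proposition \ref{existence} is one-dimensional. So the Frobenius traces of $\cV$, and hence of $\cL$, lie in $\Q(\zeta_{93})$. In particular the geometric order of $\cL$ is not divisible by $9$. Geometrically, $\cL$ is therefore the product of a Kummer sheaf and an Artin--Schreier sheaf $\cL_{\psi(f)}$, for a unique $f\in\overline{\FF}_3[t^{\pm1}]$ whose exponents are prime to $3$.

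Since $\cA$ is invariant under $\mu_{31}$, so is $f$. Since $\cA$ is self-dual, $f$ is odd and the Kummer sheaf has order at most $2$. If it were trivial, the cup product and the involution $t\mapsto-t$ would give a non-degenerate alternating form on $\cA$. But $\cA$ is irreducible and carries the Killing form. So the Kummer sheaf is $\cL_{\chi_2}$.

Next, $f$ has coefficients in $\FF_3$. Indeed, the Frobenius automorphism of $k/\FF_3$ fixes $\phi$ and changes $\chi$ by a cube. As $s^3$ is conjugate to $s$, the new character is a $W$-conjugate of $\chi$. A representation of a finite reductive group with a $\chi$-eigenvector for a Borel subgroup has an eigenvector for every $W$-conjugate of $\chi$. Apply this to the local component at $0$. By one-dimensionality, the automorphic representation is fixed by the Frobenius automorphism. By Chebotarev's theorem so are $\cV$ and $\cL$, and hence $f$.

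After replacing $z$ by $-z$ if necessary, we have $f(t)=q(t^{31})$ with
\[
q(x)=x^7+ax^5+bx+cx^{-1},\qquad a,b\in\{0,\pm1\},\quad c=\pm1.
\]
Let $\cA_0$ be the model of $\cA$ over $\FF_3$ with stalks $H^1_c(\Gm,\cL_{\chi_2}\otimes\cL_{\psi(f(t)+zt)})$. The normaliser of $E_8$ in $\GL_{248}$ is $E_8\times\Gm$. So there is a scalar $\alpha$ such that $\cA_0\otimes\alpha^{-\deg}$ has arithmetic monodromy group $E_8$. Poincar\'e duality gives $\alpha^2=3\chi_2(-1)=\Gamma_1^2$.

\medskip\noindent
\textbf{The sign of $\alpha$.}
We claim that $\alpha=c\,\Gamma_1$. The summand $\fm\cong\mathfrak{sl}_3^4$ at $\infty$ is the local Fourier transform of $\cL_{\chi_2}\otimes\cL_{\psi(ct^{-31})}$. Put $z=cu^{32}$. The function $ct^{-31}+zt$ has a non-degenerate critical point at $t=1/u$, with value $2cu^{31}$ and quadratic coefficient $cu^{33}$. By the stationary phase formula over a finite field \cite[Section 3]{AS}, $\fm$ is induced from the character
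\[
\cL_{\psi(2cu^{31})}\otimes(-c\,\Gamma_1)^{\deg}
\]
of the Weil group of $\FF_3(\!(1/u)\!)$. The corresponding line is a $P$-eigenline in one factor $\mathfrak{sl}_3$. Since $P$ acts there through $Z\cong\FF_3^2\subset\PGL_3$, this line is spanned by an invertible matrix $B$.

The eight characters of $P$ on this factor form a $\gamma^4$-orbit. They are the $\cL_{\psi(\lambda u^{31})}$ with $\lambda\in\FF_9^\times$. An element $F$ of degree one in the above Weil group acts on them by $\lambda\mapsto\lambda^3$. This map has determinant $-1$, so $F$ reverses the commutator form on $Z$. Hence $F/\alpha$ induces an outer automorphism of $\mathfrak{sl}_3$. An outer automorphism changes the sign of the determinant, so its eigenvalue on $B$ has cube $-1$. This means $(-c\,\Gamma_1/\alpha)^3=-1$, and the claim follows.

\medskip\noindent
\textbf{The fibre at zero.}
The action of $\mu_{31}$ on $t$ descends $\cA$ to a twist of $\cV$ by a character of order dividing $31$. This descent is self-dual, so the twist is trivial. Thus $\mu_{31}$ acts on the fibre at $z=0$ through $\langle s\rangle$. Taking invariants identifies the Cartan subalgebra $\ft$ with $H^1_c(\Gm,\cL_{\chi_2}\otimes\cL_{\psi(q)})$.

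The normalised Frobenius at $0$ normalises $\langle s\rangle$ and acts on it with order $30$, since $3$ is a primitive root modulo $31$. So it acts on $\ft$ as an element $w\in W$ having an eigenvalue of order $30$ modulo $31$. The characteristic polynomial of $w$ is therefore $\Phi_{30}$, and $w,w^2,w^3,w^4$ have traces $-1,1,2,1$. Put
\[
\tau_n=\frac1{\Gamma_n}\sum_{x\in\FF_{3^n}^\times}\chi_2(x)\psi(q(x)).
\]
Since $\Gamma_n=-(-\Gamma_1)^n$, the trace formula gives $\tau_n=(-c)^n\Tr(w^n)$. That is,
\begin{equation}\label{taus}
\tau_1=c,\qquad\tau_2=1,\qquad\tau_3=-2c,\qquad\tau_4=1.
\end{equation}

\medskip\noindent
\textbf{The coefficients.}
For $y\in\FF_3$ let $[y]\in\{0,\pm1\}$ be its representative. We have $\tau_1=[1+a+b+c]$, so $a+b=-1$ in $\FF_3$.

On $\FF_9^\times$ we have $\Tr q(x)=\Tr(bx+dx^{-1})$ with $d=1+a+c$. Sali\'e's formula gives $\tau_2\in\{-1,2\}$ if $bd\neq0$, and clearly $\tau_2=0$ if $b=d=0$. So exactly one of $b$ and $d$ vanishes. This leaves
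\[
(a,b,c)=(0,-1,-1),\quad(-1,0,1),\quad(-1,0,-1),\quad(1,1,1).
\]

In $\FF_{27}$ let $\theta^3=\theta+1$. Then $\theta$ has order $13$, and $\theta,\theta^2,\theta^4,\theta^8$ represent the Frobenius orbits of squares other than $1$. Their traces are $0,-1,-1,1$. It follows that
\[
-\tau_3=[1-a-c]+[c-a-b]+[a-b-1]+[b-c-1].
\]
The four triples give $\tau_3=2,-2,-1,4$. By \eqref{taus} only the first two remain.

To exclude $q=x^7-x^5+x^{-1}$, use the generator $\theta$ of $\FF_{81}^\times$ with $\theta^4=1-\theta$. We have $\theta^{40}=-1$, and the traces of $\theta^j$ for $0\le j<40$ are
\[
1000100210\quad 1112002201\quad 0221101012\quad 1221201222.
\]
In this range $\Tr q(\theta^j)$ vanishes for the $17$ even values $j\neq0,10,30$ and for the $8$ odd values $j=1,3,5,9,15,25,27,35$, and for no others. So the sum equals $3(17-8)=27$. Since $\Gamma_4=-9$, we get $\tau_4=-3$, contrary to \eqref{taus}.

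Hence $q(x)=x^7-x-x^{-1}$ and $\alpha=-\Gamma_1$. The trace function of $\cA_0\otimes\alpha^{-\deg}$ is then the one in Theorem \ref{thmC}.\qed

\begin{rem}
The choice of characteristic is essential for the three systems of type $E$. For instance, in characteristic zero the connection of type $E_8$ with slope $1/30$ and monodromy $s$ has eight distinct wild summands and eight distinct tame summands at $\infty$. Its index of rigidity is $1984+16-2040=-40$. We do not decide whether $E_6$, $E_7$ or $E_8$ occurs for a rigid connection over $\IC$, nor whether an exceptional group other than $G_2$ occurs for a tame rigid local system.
\end{rem}

\end{document}
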